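\documentclass{amsart}
\usepackage{amsthm,amsmath,amssymb}
\usepackage{fullpage}
\usepackage{hyperref}

\newcommand{\abs}[1]{\left\lvert#1\right\rvert}
\newcommand{\norm}[1]{\left\lVert#1\right\rVert}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\E}{\mathcal{E}}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\disc}{disc}
\DeclareMathOperator{\area}{area}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{Def}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newtheorem{ex}[thm]{Example}
\newtheorem{question}[thm]{Question}
\newtheorem{notation}[thm]{Notation}

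\begin{document}
\title{A polylogarithmic lower bound for the Mahler measure in terms of the length}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
  Lehmer's problem asks whether the positive logarithmic Mahler measures of irreducible integer polynomials are bounded away from zero. Dobrowolski's lower bound decays like a power of the logarithm of the degree. The known lower bounds that are independent of the degree decay at least like a power of the length, or of the number of terms.

  In this paper, we prove the lower bound $c/(\log L)^3$ for irreducible polynomials of length $L$ and arbitrary degree. More generally, $\log L$ may be replaced by the mean of $\log^+\abs{f}$ on the unit circle. As an application, we settle Lehmer's problem for every family of irreducible polynomials that is bounded in $L^q$ for some $q>0$, and for every family whose roots have bounded angular discrepancy.
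\end{abstract}
\maketitle

\section{Introduction}
Let $f=a_dz^d+\cdots+a_0\in\Z[z]$ have degree $d\ge1$ and roots $\alpha_1,\ldots,\alpha_d$. The \textit{length} of $f$ is $L(f)=\sum_j\abs{a_j}$, and its (logarithmic) \textit{Mahler measure} is
\[
  m(f)=\frac1{2\pi}\int_0^{2\pi}\log\abs{f(e^{ix})}\,dx=\log\abs{a_d}+\sum_{j=1}^d\log^+\abs{\alpha_j},
\]
where $\log^+=\max(\log,0)$. Suppose $f$ is irreducible. By Kronecker's theorem, $m(f)>0$ unless $\pm f$ is $z$ or a cyclotomic polynomial. \textit{Lehmer's problem} \cite{Lehmer} asks whether the positive values of $m(f)$ are bounded away from zero. Up to the constant, the best general result is Dobrowolski's bound \cite{Dob79}
\begin{equation}\label{eq:Dob}
  m(f)\ge c\left(\frac{\log\log d}{\log d}\right)^3\qquad(d\ge3).
\end{equation}

A second line of work seeks bounds that do not involve the degree. It begins with the inequality $m(f)\ge(\log2)/(2L(f))$ of Mignotte \cite{Mignotte}. This decays like a power of $L(f)$, whereas \eqref{eq:Dob} decays only like a power of $\log d$. In this paper, we show that logarithmic decay holds for the length as well:

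\medskip

\noindent\textbf{Corollary \ref{cor:Length}.} There is an absolute constant $c>0$ such that every irreducible $f\in\Z[z]$ with $m(f)>0$ satisfies
\[
  m(f)\ge\frac{c}{(\log L(f))^3}.
\]

\medskip

For example, if $f$ has $k$ nonzero coefficients, all equal to $\pm1$, then $m(f)\ge c/(\log k)^3$ whatever the exponents are. The proof uses much less than a bound on the length. Put
\[
  m_+(f)=\frac1{2\pi}\int_0^{2\pi}\log^+\abs{f(e^{ix})}\,dx,
\]
so that $m(f)\le m_+(f)\le\log L(f)$. Our main result is:

\medskip

\noindent\textbf{Theorem \ref{thm:Main}.} There is an absolute constant $c>0$ such that every irreducible $f\in\Z[z]$ with $m(f)>0$ satisfies
\[
  m(f)\ge\frac{c}{(1+m_+(f))^3}.
\]

\medskip

Thus a sequence of irreducible polynomials whose positive Mahler measures tend to zero must tend to infinity in $L^q$ for every $q>0$ (Corollary \ref{cor:Lq}). The angular discrepancy of the roots must also tend to infinity (Corollary \ref{cor:Discrepancy}).

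The proof replaces $\log\abs f$ by a larger function with no singularities. In Section \ref{sec:Admissible} we show that resultants can be bounded using any such function that satisfies a one-sided inequality. In Section \ref{sec:Majorants} we construct one whose Dirichlet energy, divided by $d$, is controlled by $m_+(f)$. In Section \ref{sec:Arithmetic} we show that this normalized energy can take the place of $\log d$ in \eqref{eq:Dob}. Section \ref{sec:Applications} combines these results and poses two questions.

Lehmer's problem in general remains open. Corollary \ref{cor:Length} improves on \eqref{eq:Dob} only when $\log L(f)$ is small compared with $\log d/\log\log d$.

\medskip

\noindent\textbf{Relation to other work.} See \cite{Smyth} for a survey. Stewart \cite{Stewart} obtained a bound of the same order as Mignotte's. Dobrowolski, Lawton and Schinzel \cite{DLS} gave the first bound depending only on the number $k$ of nonzero coefficients. Dobrowolski \cite{Dob06} improved it; for irreducible $f$ he obtained $e^{m(f)}\ge1+0.17/(2^nn!)$ with $n=\lceil k/2\rceil$. A recent preprint of Chen, which I know only through its description in \cite{Signed}, gives the bound $2^{-18}k^{-3}$. For irreducible $f$, Corollary \ref{cor:Length} implies a bound of this order (Remark \ref{rem:Terms}), and replaces $k$ by $\log k$ whenever the coefficients are bounded by a fixed power of $k$. On the other hand, the general bounds of \cite{DLS,Dob06} and Chen's bound allow cyclotomic factors, and ours does not. The quantity $\exp m_+(f)$ is studied by Dubickas and Pritsker in \cite{DP}.

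The plan of Section \ref{sec:Arithmetic} is Dobrowolski's: one gives a large weight to the roots of $f$, and compares them with their $p$th powers for many primes $p$. Our quadratic form is a regularized version of the logarithm of the confluent Vandermonde determinant used by Cantor and Straus \cite{CS}. The closest precursor of Theorem \ref{thm:Energy} is due to Matveev \cite{Matveev}, who showed that a large discriminant lets one replace $d$ in \eqref{eq:Dob} by a smaller parameter. Our proof of Theorem \ref{thm:Main} does not use the discriminant. Positivity of regularized energy is familiar from the work of Favre and Rivera-Letelier \cite{FRL}, and congruences at primes ramified in a cyclotomic subfield were used by Amoroso and Zannier \cite{AZ}. The tools in Section \ref{sec:Majorants} are classical: Vitali's covering lemma, a stopping-time argument, Kolmogorov's weak-type estimate (see \cite{Garnett}), and Lipschitz envelopes.

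\section{Admissible functions and their energy}\label{sec:Admissible}
\subsection{Admissible functions}
\begin{notation}
  Let $\T=\R/2\pi\Z$. By a \textit{function} on $\T$ we mean an integrable $w:\T\to[-\infty,\infty)$ such that $e^w$ is continuous. We regard $w$ also as a periodic function on $\R$, and write
  \[
    \widehat w(n)=\frac1{2\pi}\int_0^{2\pi}w(x)e^{-inx}\,dx,\qquad m(w)=\widehat w(0),\qquad\norm w_q=\left(\frac1{2\pi}\int_0^{2\pi}\abs{w(x)}^q\,dx\right)^{1/q}.
  \]
  For nonzero $f\in\C[z]$ we put $u_f(x)=\log\abs{f(e^{ix})}$ and $m(f)=m(u_f)$. The notation $A\ll B$ means that $A\le CB$ for an absolute constant $C$. All constants in this paper are effectively computable.
\end{notation}
For $y>0$, let $P_y$ be the Poisson operator
\begin{equation}\label{eq:Poisson}
  P_yw(x)=\frac1\pi\int_\R\frac{y\,w(t)}{(x-t)^2+y^2}\,dt=\sum_{n\in\Z}\widehat w(n)e^{-\abs ny+inx}.
\end{equation}
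It preserves inequalities and constants, and $P_yP_t=P_{y+t}$.
\begin{Def}\label{Def:Admissible}
  Let $d>0$ be real. A function $w$ on $\T$ is \textit{$d$-admissible} if
  \[
    w(x)\le P_yw(x)+dy/2\qquad\text{for all $x\in\T$ and $y>0$.}
  \]
\end{Def}
Admissibility is preserved by translating, by adding a constant, and by applying $P_y$. If $v$ is $d$-admissible, $w$ is $e$-admissible and $a>0$, then $av$ is $ad$-admissible and $v+w$ is $(d+e)$-admissible. A $d$-admissible $w$ satisfies $P_yw\le P_{y+t}w+dt/2$ for all $t>0$, and hence
\begin{equation}\label{eq:Density}
  d+2\,\partial_yP_yw\ge0.
\end{equation}

For $\alpha\in\C$, put $\alpha^*=\alpha$ if $\abs\alpha\le1$, and $\alpha^*=1/\overline\alpha$ otherwise. We will use two elementary inequalities:
\begin{align}
  \abs{1-t}&\le e^{y/2}\abs{1-e^{-y}t}&&(\abs t\le1,\ y>0),\label{eq:Shrink}\\
  \abs{\alpha-\beta}&\le\max(1,\abs\alpha)\max(1,\abs\beta)\abs{1-\overline{\alpha^*}\beta^*}&&(\alpha,\beta\in\C).\label{eq:Reflect}
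\end{align}
The first follows from $\abs{1-rt}^2-r\abs{1-t}^2=(1-r)(1-r\abs t^2)$ with $r=e^{-y}$. The second is an equality if exactly one of $\alpha,\beta$ lies outside the closed unit disc. In the other cases it is the standard inequality $\abs{\alpha^*-\beta^*}\le\abs{1-\overline{\alpha^*}\beta^*}$.

\begin{lem}\label{lem:PolyAdmissible}
  If $f\in\C[z]$ has degree $d\ge1$, then $u_f$ is $d$-admissible.
\end{lem}
\begin{proof}
  For $\abs z=1$ we have $\abs{z-\alpha}=\max(1,\abs\alpha)\abs{1-\overline{\alpha^*}z}$. Summing over the roots of $f$, with multiplicity, gives
  \begin{equation}\label{eq:Extension}
    u_f(x)=m(f)+\sum_\alpha\log\abs{1-\overline{\alpha^*}e^{ix}},\qquad
    P_yu_f(x)=m(f)+\sum_\alpha\log\abs{1-\overline{\alpha^*}e^{-y+ix}}.
  \end{equation}
  Now apply \eqref{eq:Shrink} to each term.
\end{proof}

\subsection{Energy and resultants}
\begin{Def}\label{Def:Energy}
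  The \textit{energy} of a function $w$ on $\T$ is $\E(w)=2\sum_{n\in\Z}\abs n\abs{\widehat w(n)}^2$. On functions of finite energy, the associated real, symmetric, positive semidefinite form is
  \[
    \E(v,w)=2\sum_{n\in\Z}\abs n\,\widehat v(n)\overline{\widehat w(n)}.
  \]
  An \textit{admissible majorant} of a polynomial $f\in\C[z]$ of degree $d\ge1$ is a $d$-admissible function $w\ge u_f$ of finite energy.
\end{Def}
By \eqref{eq:Extension}, $\widehat{u_f}(n)=-\frac1{2n}\sum_\alpha(\overline{\alpha^*})^n$ for $n\ge1$. Thus, if $\alpha$ and $\beta$ run over the roots of $f$ and $g$,
\begin{equation}\label{eq:PolyEnergy}
  \E(P_yu_f,P_yu_g)=-\sum_{\alpha,\beta}\log\abs{1-e^{-2y}\overline{\alpha^*}\beta^*}.
\end{equation}

\begin{ex}\label{ex:Poisson}
  For any $f$ of degree $d$ and any $y>0$, the function $w=P_yu_f+dy/2$ is an admissible majorant. Take $f=(z^n-1)^s$, so that $d=ns$ and $\norm{u_f}_1$ is a constant multiple of $s$. For $K\ge2$ and $y=1/(Kn)$, we get
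  \[
    m(w)=\frac s{2K},\qquad\E(w)=-ds\log(1-e^{-2/K})\ll ds\log K.
  \]
  Theorem \ref{thm:Majorant} will give nearly the same estimates for every polynomial, with $\norm{u_f-m(f)}_1$ in place of $s$.
\end{ex}

\begin{prop}\label{prop:Resultant}
  Let $f,g\in\C[z]$ have degrees $d,e\ge1$ and admissible majorants $v,w$, respectively. Then
  \[
    \log\abs{\Res(f,g)}\le e\,m(v)+d\,m(w)-\E(v,w).
  \]
\end{prop}
\begin{proof}
  For $y>0$, a $d$-admissible $\varphi$ and an $e$-admissible $\psi$, put
  \[
    I_y(\varphi,\psi)=e\,m(\varphi)+d\,m(\psi)+dey-\E(P_y\varphi,P_y\psi).
  \]
  By \eqref{eq:Reflect}, \eqref{eq:Shrink} (with $2y$ in place of $y$) and \eqref{eq:PolyEnergy}, we have $\log\abs{\Res(f,g)}\le I_y(u_f,u_g)$. By Parseval's identity,
  \[
    I_y(\varphi,\psi)=d\,m(\psi)+dey+m\bigl(P_y\varphi\cdot(e+2\,\partial_yP_y\psi)\bigr).
  \]
  So \eqref{eq:Density} shows that $I_y$ is nondecreasing in $\varphi$. By symmetry it is nondecreasing in $\psi$. Hence
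  \[
    I_y(u_f,u_g)\le I_y(v,u_g)\le I_y(v,w).
  \]
  Since $v$ and $w$ have finite energy, letting $y\to0$ gives the result.
\end{proof}

\subsection{Rotations and power maps}
For a prime $p$, define
\[
  A_pw(x)=\frac1p\sum_{j=0}^{p-1}w\left(x+\frac{2\pi j}p\right),\qquad T_pw(x)=\sum_{j=0}^{p-1}w\left(\frac{x+2\pi j}p\right).
\]
If $f=\prod_\alpha(z-\alpha)$, we write $f_p=\prod_\alpha(z-\alpha^p)$; then $u_{f_p}=T_pu_f$. The operator $A_p$ keeps the Fourier coefficients with index divisible by $p$ and removes the others, while $\widehat{T_pw}(n)=p\,\widehat w(pn)$. Therefore
\begin{equation}\label{eq:Operators}
  m(A_pw)=m(w),\qquad m(T_pw)=p\,m(w),\qquad\E(T_pw)=p\,\E(A_pw)=p\,\E(w,A_pw)\le p\,\E(w)
\end{equation}
for $w$ of finite energy. Both operators preserve inequalities and $d$-admissibility. For $T_p$, the latter follows from $P_yT_p=T_pP_{y/p}$ and $T_p1=p$.

For integer polynomials, the last inequality in \eqref{eq:Operators} can usually be improved a great deal.
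\begin{lem}\label{lem:Rotation}
  Let $g\in\Z[z]$ be monic of degree $e\ge1$, and suppose the $p$th powers of its $e$ roots are distinct and nonzero. Then every admissible majorant $v$ of $g$ satisfies
  \[
    \E(T_pv)\le\E(v)+2pe\,m(v).
  \]
\end{lem}
\begin{proof}
  Let $\zeta=e^{2\pi i/p}$. The number $\prod_{j=1}^{p-1}\prod_{g(\beta)=0}g(\zeta^j\beta)$ is a rational integer, and it is nonzero by hypothesis. The function $v_j(x)=v(x+2\pi j/p)$ is an admissible majorant of $g(\zeta^jz)$. So Proposition \ref{prop:Resultant} gives
  \[
    0\le\sum_{j=1}^{p-1}\log\abs{\Res(g(z),g(\zeta^jz))}\le2(p-1)e\,m(v)-\sum_{j=1}^{p-1}\E(v,v_j).
  \]
  By \eqref{eq:Operators} the last sum is $\E(T_pv)-\E(v)$. Finally, $m(v)\ge m(g)\ge0$.
\end{proof}

\section{Admissible majorants of small energy}\label{sec:Majorants}
In this section we construct (Theorem \ref{thm:Majorant}) an admissible majorant of an arbitrary complex polynomial, with control on both its mean and its energy. No arithmetic is involved.

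\subsection{The energy of a Lipschitz admissible function}
The next estimate depends only logarithmically on the Lipschitz constant. This is due to admissibility.
\begin{prop}\label{prop:Lipschitz}
  Let $K\ge2$, and let $w$ be $d$-admissible and $Kd$-Lipschitz. Then
  \[
    \E(w)\ll d\norm w_1\log K.
  \]
\end{prop}
\begin{proof}
  On the upper half-plane, define
  \[
    G(x+iy)=2\,\partial_yP_yw(x)+2i\,\partial_xP_yw(x).
  \]
  This function is holomorphic and $2\pi$-periodic, and it tends to $0$ uniformly as $y\to\infty$. We have $\re G\ge-d$ by \eqref{eq:Density}, and $\abs{\im G}\le2Kd$. Let $S=[0,2\pi)\times(0,\infty)$, and put
  \[
    a(\lambda)=\area\{z\in S:\abs{G(z)}>\lambda\}.
  \]
  By \eqref{eq:Poisson} and Parseval's identity,
  \begin{equation}\label{eq:LayerCake}
    2\pi\,\E(w)=\iint_S(\im G)^2\,dx\,dy\le\int_0^{2Kd}2\lambda\,a(\lambda)\,d\lambda.
  \end{equation}

  \medskip

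  \noindent\textbf{Step 1.} We show that
  \begin{equation}\label{eq:WeakOne}
    a(\lambda)\ll\norm w_1/\lambda\qquad\text{for all }\lambda>0.
  \end{equation}
  Put $\nu(x,r)=\int_{x-r}^{x+r}\abs{w(t)}\,dt$, and for $\tau>0$ let $\Omega_\tau=\{(x,r)\in S:\nu(x,r)>\tau r^2\}$. We claim that $\area\Omega_\tau\ll\norm w_1/\tau$.

  For $r\ge1$ we have $\nu(x,r)\le9r\norm w_1$ by periodicity. So the points of $\Omega_\tau$ with $r\ge1$ satisfy $r<9\norm w_1/\tau$, and they cover an area $\ll\norm w_1/\tau$. Now apply Vitali's covering lemma to the intervals $(x-r,x+r)$ with $(x,r)\in\Omega_\tau$ and $r<1$. It gives a disjoint subfamily, with centers $x_i$ and radii $r_i$, such that every interval in the family meets one with $r_i\ge r/2$. Then $\abs{x-x_i}\le3r_i$ and $r\le2r_i$. So the part of $\Omega_\tau$ with $r<1$ has area at most
  \[
    12\sum_ir_i^2\le\frac{12}\tau\sum_i\nu(x_i,r_i)\le\frac{12}{\tau}\int_{-1}^{2\pi+1}\abs{w(t)}\,dt\ll\frac{\norm w_1}\tau.
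  \]
  This proves the claim. Differentiating \eqref{eq:Poisson} and splitting the integral dyadically, we get
  \[
    \abs{G(x+iy)}\le\frac2\pi\int_\R\frac{\abs{w(t)}\,dt}{(x-t)^2+y^2}\le\frac8\pi\sum_{j\ge0}\frac{\nu(x,2^jy)}{(2^jy)^2}.
  \]
  Let $\tau_j=2^{-j/2}\lambda/10$, so that $\frac8\pi\sum_{j\ge0}\tau_j<\lambda$. If $(x,y)\in S$ and $\abs{G(x+iy)}>\lambda$, then $(x,2^jy)\in\Omega_{\tau_j}$ for some $j$. Hence $a(\lambda)\le\sum_j2^{-j}\area\Omega_{\tau_j}$, and \eqref{eq:WeakOne} follows.

  \medskip

  \noindent\textbf{Step 2.} We show that
  \begin{equation}\label{eq:WeakTwo}
    a(\lambda)\ll(d/\lambda)^2a(d)\qquad\text{for all }\lambda\ge400d.
  \end{equation}
  Put $\Phi=G+2d$. Since $\re\Phi>0$, the Schwarz--Pick lemma gives $\abs{\Phi'}\le\re\Phi/y$. In particular,
  \begin{equation}\label{eq:Pick}
    \abs{\nabla\log\abs\Phi}\le1/y.
  \end{equation}
  Choose an integer $N\ge1$ such that $\abs G\le d$ for $y\ge2\pi N$. Call an interval \textit{dyadic} if it is obtained from $I_0=[0,2\pi N)$ by zero or more bisections. For a dyadic interval $I$ with midpoint $x_I$, put
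  \[
    z_I=x_I+i\abs I,\qquad Q_I=I\times[\abs I/2,\abs I).
  \]
  The rectangles $Q_I$ tile $I_0\times(0,2\pi N)$. By \eqref{eq:Pick}, the ratio $\abs{\Phi(z)/\Phi(z_I)}$ lies in $[1/4,4]$ for $z\in Q_I$.

  Call $I$ \textit{heavy} if $\abs{\Phi(z_I)}>12d$, and let $\mathcal M$ be the set of maximal heavy dyadic intervals. If $I$ is heavy, then $\abs\Phi>3d$ on $Q_I$, so $\abs G>d$ there. Thus
  \begin{equation}\label{eq:Heavy}
    \sum_{I\in\mathcal M}\abs I^2\le2Na(d).
  \end{equation}
  The interval $I_0$ is not heavy. So each $I\in\mathcal M$ has a parent $I'$ that is not heavy, and $z_I\in Q_{I'}$. This gives
  \begin{equation}\label{eq:Top}
    \abs{\Phi(z_I)}\le48d\qquad(I\in\mathcal M).
  \end{equation}

  Suppose $z\in I_0\times(0,\infty)$ and $\abs{G(z)}>\lambda$. Then $\abs{\Phi(z)}>\lambda/2$, and $z$ lies in the rectangle of a heavy interval. So for some $I\in\mathcal M$, the point $z$ lies in
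  \[
    Z_I=\{z\in I\times(0,\abs I):\abs{\Phi(z)}>\lambda/2\}.
  \]
  We bound the height of $Z_I$, and then the length of its horizontal slices. By \eqref{eq:Pick} and \eqref{eq:Top}, we have $\abs{\Phi(x+iy)}\le96d\abs I/y$ on $I\times(0,\abs I)$. Hence every point of $Z_I$ has
  \[
    y<192\,d\abs I/\lambda<\abs I/2.
  \]
  Next, the function $\psi=\re\bigl(\Phi/(\Phi+\lambda/2)\bigr)$ is harmonic with values in $[0,1]$. It is at least $1/2$ wherever $\abs\Phi\ge\lambda/2$, and $\psi(z_I)\le96d/\lambda$ by \eqref{eq:Top}. Fix $0<y<\abs I/2$. The Poisson kernel of the half-plane $\{\im z>y\}$, with pole at $z_I$, is at least $1/(2\pi\abs I)$ on the segment $I+iy$. So if the slice of $Z_I$ at height $y$ has length $\ell$, then
  \[
    \frac{\ell}{4\pi\abs I}\le\psi(z_I)\le\frac{96d}\lambda.
  \]
  It follows that $\area Z_I\ll(d/\lambda)^2\abs I^2$. Since $Na(\lambda)\le\sum_{I\in\mathcal M}\area Z_I$, we obtain \eqref{eq:WeakTwo} from \eqref{eq:Heavy}.

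  \medskip

  \noindent\textbf{Step 3.} By \eqref{eq:WeakOne} and \eqref{eq:WeakTwo}, $\lambda\,a(\lambda)\ll\norm w_1\min(1,d/\lambda)$ for all $\lambda>0$. Substituting this into \eqref{eq:LayerCake} completes the proof.
\end{proof}

\subsection{Lipschitz envelopes}
The majorant in Example \ref{ex:Poisson} smooths $u_f$ at the same scale everywhere. We use instead a majorant that changes $u_f$ only near the places where it is steep.
\begin{Def}\label{Def:Envelope}
  Let $u$ be a function on $\T$, and let $\Lambda>0$. The \textit{$\Lambda$-envelope} of $u$ is
  \[
    u^\Lambda(x)=\max_{t\in\R}\bigl(u(x+t)-\Lambda\abs t\bigr).
  \]
\end{Def}
This is the least $\Lambda$-Lipschitz function that is $\ge u$. As $\Lambda\to\infty$ it decreases pointwise to $u$, so $m(u^\Lambda)\to m(u)$ by monotone convergence.
\begin{lem}\label{lem:Envelope}
  Let $u$ be $d$-admissible, and let $\Lambda>0$. Then:
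  \begin{enumerate}
  \item $u^\Lambda$ is $d$-admissible, and
  \item $m(u^\Lambda)-m(u^{2\Lambda})\le16\pi\,\E(u^{2\Lambda})/\Lambda$.
  \end{enumerate}
\end{lem}
\begin{proof}
  For each $t$, the function $x\mapsto u(x+t)-\Lambda\abs t$ is $d$-admissible and at most $u^\Lambda$. It is therefore at most $P_yu^\Lambda+dy/2$. Taking the maximum over $t$ gives (1).

  For (2), put $v=u^{2\Lambda}$. Since $u\le v\le u^\Lambda$, we have $v^\Lambda=u^\Lambda$. Fix $x$ such that $\eta=u^\Lambda(x)-v(x)$ is positive, and choose $t$ with
  \[
    v(x+t)-v(x)=\Lambda\abs t+\eta.
  \]
  As $v$ is $2\Lambda$-Lipschitz, $\abs t\ge\eta/\Lambda$. For the same reason, every $s$ between $3t/4$ and $t$ satisfies $v(x+s)-v(x)\ge\Lambda\abs t/2\ge\Lambda\abs s/2$. Hence
  \[
    \int_\R\frac{(v(x+s)-v(x))^2}{s^2}\,ds\ge\frac\Lambda{16}\bigl(u^\Lambda(x)-v(x)\bigr).
  \]
  This also holds trivially when $\eta=0$. Now average over $x\in\T$. By Parseval's identity and the formula $\int_\R\abs{e^{ins}-1}^2s^{-2}\,ds=2\pi\abs n$, the left side has mean $\pi\,\E(v)$.
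\end{proof}

\begin{thm}\label{thm:Majorant}
  There is an absolute constant $C_1\ge1$ with the following property. Let $f\in\C[z]$ have degree $d\ge1$, let $H\ge\norm{u_f-m(f)}_1$, and let $K\ge2$. Then $f$ has an admissible majorant $w$ such that
  \[
    m(w)\le m(f)+\frac{C_1H\log K}K,\qquad\E(w)\le C_1dH\log K.
  \]
\end{thm}
\begin{proof}
  After scaling $f$, we may assume that $m(f)=0$. Put $u=u_f$, and for $\kappa\ge2$ put $\varepsilon(\kappa)=m(u^{\kappa d})\ge0$. Since $u^{\kappa d}\ge u$, we have $\norm{u^{\kappa d}}_1\le H+\varepsilon(\kappa)$. By Lemma \ref{lem:PolyAdmissible}, Lemma \ref{lem:Envelope}(1) and Proposition \ref{prop:Lipschitz},
  \begin{equation}\label{eq:EnvelopeEnergy}
    \E(u^{\kappa d})\ll d\,(H+\varepsilon(\kappa))\log\kappa.
  \end{equation}
  Combining this with Lemma \ref{lem:Envelope}(2), we find an absolute constant $C$ such that
  \[
    H+\varepsilon(\kappa)\le\bigl(H+\varepsilon(2\kappa)\bigr)\left(1+\frac{C\log\kappa}\kappa\right).
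  \]
  Apply this with $\kappa=K,2K,4K,\ldots$, and recall that $\varepsilon(\kappa)\to0$ as $\kappa\to\infty$. We get
  \[
    H+\varepsilon(K)\le H\exp\Biggl(C\sum_{j\ge0}\frac{\log(2^jK)}{2^jK}\Biggr).
  \]
  The exponent is $\ll(\log K)/K\le1$, so $\varepsilon(K)\ll H(\log K)/K$. By \eqref{eq:EnvelopeEnergy}, the function $w=u^{Kd}$ has both of the required properties.
\end{proof}

\section{Admissible majorants of integer polynomials}\label{sec:Arithmetic}
We now show (Theorem \ref{thm:Energy}) that for an irreducible integer polynomial with positive Mahler measure, an admissible majorant cannot have both small mean and small energy.

\subsection{Primes at which the degree drops}
Proofs of \eqref{eq:Dob} often begin by passing to another algebraic number $\alpha$, for which $\Q(\alpha^p)=\Q(\alpha)$ for all $p$; see \cite{Rausch}. That reduction gives no control on the length or the energy. We therefore treat the primes with $\Q(\alpha^p)\ne\Q(\alpha)$ directly. Write $\mu_p$ for the group of $p$th roots of unity.

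We will use Capelli's theorem in the following form \cite[Ch.~VI, Theorem 9.1]{Lang}: if $p$ is an odd prime and $a$ is not a $p$th power in a field $F$, then $z^{p^j}-a$ is irreducible over $F$ for all $j\ge1$.

\begin{lem}\label{lem:Drop}
  Let $\alpha\ne0$ be an algebraic integer with minimal polynomial $f$, and let $p$ be an odd prime. Suppose that $f\notin\Z[z^p]$ and $\Q(\alpha^p)\ne\Q(\alpha)$. Then:
  \begin{enumerate}
  \item $\mu_p\subseteq\Q(\alpha)$,
  \item $\Q(\alpha^{p^2})=\Q(\alpha^p)$, and
  \item $f(\zeta\alpha^p)/p$ is an algebraic integer for every $\zeta\in\mu_p$.
  \end{enumerate}
\end{lem}
\begin{proof}
  Let $F=\Q(\alpha^p)$, and let $g$ be the minimal polynomial of $\alpha^p$. If $z^p-\alpha^p$ were irreducible over $F$, then comparing degrees would give $f(z)=g(z^p)$. So $\alpha^p=\beta^p$ for some $\beta\in F$. The element $\zeta_0=\alpha/\beta$ of $\mu_p$ lies in $\Q(\alpha)$ but not in $F$. This proves (1), and shows that $F\cap\mu_p=\{1\}$.

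  Let $a=\alpha^{p^2}=\beta^{p^2}$ and $F'=\Q(a)$, so that $[F:F']\le p$. The polynomial $z^{p^2}-a$ has the root $\beta\in F$, so it is reducible over $F'$. Thus $a=\gamma^p$ for some $\gamma\in F'$. Then $\alpha^p/\gamma\in F\cap\mu_p=\{1\}$, which proves (2).

  Let $h\in\Z[\zeta_0][z]$ be the minimal polynomial of $\alpha$ over $\Q(\zeta_0)$. By (1), $f$ is the product of the $p-1$ conjugates $h^\sigma$, where $\sigma$ runs over the automorphisms of $\Q(\zeta_0)$. Put $\varpi=1-\zeta_0$. Each $\sigma$ acts trivially on $\Z[\zeta_0]/(\varpi)=\Z/p\Z$, so all of the $h^\sigma$ are congruent modulo $\varpi$ to a single $h_0\in\Z[z]$. In the ring of integers of $\Q(\alpha)$, we then have
  \[
    h^\sigma(\zeta\alpha^p)\equiv h_0(\alpha^p)\equiv h_0(\alpha)^p\equiv h(\alpha)^p=0\pmod\varpi.
  \]
  So $f(\zeta\alpha^p)$ is divisible by $\varpi^{p-1}$, which is a unit multiple of $p$. This proves (3).
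\end{proof}

\subsection{A lower bound in terms of the energy}
\begin{thm}\label{thm:Energy}
  There is an absolute constant $c_1>0$ with the following property. Let $f\in\Z[z]$ be irreducible of degree $d\ge1$, with $m(f)>0$. Let $W\ge3$, and let $w$ be an admissible majorant of $f$ with $\E(w)\le dW$. Then
  \[
    m(w)\ge c_1\left(\frac{\log W}W\right)^3.
  \]
\end{thm}
\begin{proof}
  Put $\delta=m(w)$, so that $\delta\ge m(f)>0$.

  \medskip

  \noindent\textbf{Step 0.} If the leading coefficient of $f$ is not $\pm1$, then $\delta\ge\log2$ and we are done. So assume $f$ is monic. Suppose $f(z)=g(z^p)$ for a prime $p$. Then $g$ is irreducible of degree $d/p$, and $m(g)=m(f)$. Since $f_p=g^p$, the function $p^{-1}T_pw$ is an admissible majorant of $g$. By \eqref{eq:Operators}, it has mean $\delta$ and energy at most $(d/p)W$. We may thus replace $f$ by $g$. Repeating this, we may assume that $f\notin\Z[z^p]$ for every prime $p$.

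  \medskip

  \noindent\textbf{Step 1.} Let $\alpha=\alpha_1,\ldots,\alpha_d$ be the roots of $f$. To each odd prime $p$ we attach an integer $n_p$, a polynomial $F_p$, and a function $w_p$:
  \[
    \begin{array}{llll}
      n_p=1,&F_p=\displaystyle\prod_{j=1}^d(z-\alpha_j^p),&w_p=T_pw,&\quad\text{if }\Q(\alpha^p)=\Q(\alpha);\\[3ex]
      n_p=p,&F_p=\displaystyle\prod_{\zeta\in\mu_p}\prod_{j=1}^d(z-\zeta\alpha_j^p),&w_p=A_pT_pw,&\quad\text{if }\Q(\alpha^p)\ne\Q(\alpha).
    \end{array}
  \]
  We also put $n_1=1$, $F_1=f$ and $w_1=w$. In all cases $F_p\in\Z[z]$ is monic of degree $n_pd$, the function $n_pw_p$ is an admissible majorant of $F_p$, and $m(w_p)=p\delta$. We claim that for every odd prime $p$,
  \begin{equation}\label{eq:Diagonal}
    \E(w_p)\le dW+2pd\delta.
  \end{equation}
  If $\Q(\alpha^p)=\Q(\alpha)$, this is Lemma \ref{lem:Rotation}. Otherwise, write $f_p=g^r$, where $g$ is the minimal polynomial of $\alpha^p$. Then $g$ has degree $d/r$, and $v=r^{-1}T_pw$ is an admissible majorant of $g$ with mean $p\delta/r$. By Lemma \ref{lem:Drop}(2), Lemma \ref{lem:Rotation} applies to $g$ and $v$. Multiplying its conclusion by $r^2$ and using \eqref{eq:Operators}, we get
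  \[
    p\,\E(w_p)=\E(T_pT_pw)\le\E(T_pw)+2p^2d\delta\le p\,\E(w)+2p^2d\delta.
  \]
  This proves \eqref{eq:Diagonal}.

  \medskip

  \noindent\textbf{Step 2.} Every root of $F_p$ has absolute logarithmic Weil height $p\,m(f)/d$. Since $m(f)>0$, the polynomials $F_1,F_3,F_5,F_7,\ldots$ are pairwise coprime, and their resultants are nonzero integers.

  Moreover, if $p$ is an odd prime, then $f(\gamma)/p$ is an algebraic integer for every root $\gamma$ of $F_p$. When $n_p=1$ this follows from $f(z^p)\equiv f(z)^p\pmod p$. When $n_p=p$ it is Lemma \ref{lem:Drop}(3), applied to each $\alpha_j$. Hence $\abs{\Res(f,F_p)}\ge p^{n_pd}$.

  Now apply Proposition \ref{prop:Resultant} to the majorants $n_pw_p$ and $n_qw_q$, and divide by $n_pn_q$. For distinct odd primes $p$ and $q$, we obtain
  \begin{equation}\label{eq:OffDiagonal}
    \E(w,w_p)\le(p+1)d\delta-d\log p,\qquad\E(w_p,w_q)\le(p+q)d\delta.
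  \end{equation}

  \medskip

  \noindent\textbf{Step 3.} For $X\ge2$, let $J$ be the number of primes in $(X,2X]$. By Chebyshev's estimates, $J\ge c_0X/\log X$ for an absolute constant $0<c_0\le1$. We take
  \[
    X=\frac{2W^2}{c_0\log W},\qquad s=\frac{J\log X}W.
  \]
  Then $\log W\le\log X\ll W$, so $s\ll J$ and
  \begin{equation}\label{eq:ManyPrimes}
    J(\log X)^2\ge c_0X\log X\ge2W^2.
  \end{equation}
  Since energy is nonnegative, \eqref{eq:Diagonal} and \eqref{eq:OffDiagonal} give
  \[
    0\le\frac1d\,\E\Biggl(sw+\sum_{X<p\le2X}w_p\Biggr)\le(s^2+J)W-2sJ\log X+4X\delta\,(2sJ+J^2).
  \]
  By the choice of $s$ and \eqref{eq:ManyPrimes},
  \[
    (s^2+J)W-2sJ\log X=JW-\frac{J^2(\log X)^2}W\le-\frac{J^2(\log X)^2}{2W}.
  \]
  Therefore $\delta\gg(\log X)^2/(XW)\gg(\log W/W)^3$.
\end{proof}

\begin{ex}
  We continue Example \ref{ex:Poisson}, to see that Theorem \ref{thm:Energy} contains \eqref{eq:Dob} for large $d$. Let $f$ be monic and irreducible with $0<m(f)\le1$, and take $w=P_yu_f+dy/2$ with $y=d^{-2}$. Then $m(w)=m(f)+1/(2d)$. Applying \eqref{eq:Shrink} and \eqref{eq:Reflect} to the terms $\alpha\ne\beta$ in \eqref{eq:PolyEnergy} gives
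  \[
    \E(w)\le-d\log(1-e^{-2y})+d^2y+2d\,m(f)-\log\abs{\disc f}\ll d\log d.
  \]
  So we may take $W$ to be a constant multiple of $\log d$.
\end{ex}

\section{Applications to Lehmer's problem}\label{sec:Applications}
Throughout this section, $f\in\Z[z]$ is irreducible of degree $d\ge1$, and $m(f)>0$.

\begin{thm}\label{thm:Main}
  We have $m(f)\gg(1+m_+(f))^{-3}$.
\end{thm}
\begin{proof}
  Put $H=3+2m_+(f)$. Since $u_f-m(f)$ has mean zero and $m(f)>0$,
  \[
    \norm{u_f-m(f)}_1=2m\bigl(\max(u_f-m(f),0)\bigr)\le2m_+(f)\le H.
  \]
  Let $B\ge1$ be an absolute constant, to be chosen, and put $K=BH^5$ and $W=C_1H\log K$. Then
  \begin{equation}\label{eq:W}
    3\le H\le W\le C_1(5+\log B)H\log H.
  \end{equation}
  By Theorem \ref{thm:Majorant}, $f$ has an admissible majorant $w$ with $\E(w)\le dW$ and $m(w)\le m(f)+W/K$. So Theorem \ref{thm:Energy} gives
  \[
    m(f)\ge c_1\left(\frac{\log W}W\right)^3-\frac WK.
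  \]
  By \eqref{eq:W}, $W^4/K\ll(5+\log B)^4/B$. Fix $B$ so large that $W^4/K\le c_1/2$ for all $H\ge3$. Using $\log W\ge\log H\ge1$ and \eqref{eq:W} again, we conclude that
  \[
    m(f)\ge\frac{c_1}2\left(\frac{\log W}W\right)^3\gg\left(\frac{\log H}{H\log H}\right)^3=\frac1{H^3}.\qedhere
  \]
\end{proof}

\begin{cor}\label{cor:Length}
  We have $m(f)\gg(\log L(f))^{-3}$.
\end{cor}
\begin{proof}
  On the unit circle $\abs f\le L(f)$. Also $L(f)\ge2$, since $m(f)>0$. Thus $1+m_+(f)\ll\log L(f)$.
\end{proof}

\begin{rem}\label{rem:Terms}
  Suppose $f$ has $k$ nonzero coefficients, the largest of which has absolute value $A$. Corollary \ref{cor:Length} gives $m(f)\gg(\log(kA))^{-3}$. Dobrowolski and Smyth \cite[Theorem 1]{DS} proved that $A\le2^{k-2}e^{m(f)}$. So either $m(f)\ge1$ or $\log(kA)\ll k$, and in both cases $m(f)\gg k^{-3}$.
\end{rem}

Write $\norm f_q$ for the $L^q$ mean of $\abs f$ on the unit circle. As $q\to0$, it decreases to $e^{m(f)}$. So Lehmer's problem is equivalent to the limiting case $q=0$ of the last sentence of the next corollary.
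\begin{cor}\label{cor:Lq}
  For every $q>0$,
  \[
    m(f)\gg\left(1+\frac{\log(1+\norm f_q^q)}q\right)^{-3}.
  \]
  In particular, $m(f)$ is bounded away from zero on any family in which $\norm f_q$ is bounded.
\end{cor}
\begin{proof}
  We have $q\log^+\abs f\le\log(1+\abs f^q)$. By concavity of the logarithm, $q\,m_+(f)\le\log(1+\norm f_q^q)$.
\end{proof}
For $q<1$, a bound on the $L^q$ mean of an integer polynomial does not bound its number of terms, as the polynomials $1+z+\cdots+z^n$ show.

Our last application concerns the arguments of the roots.
\begin{Def}
  The \textit{angular discrepancy} of $f$ is
  \[
    \Delta(f)=\sup_I\abs{\#\{j:\arg\alpha_j\in I\}-\frac{d\abs I}{2\pi}},
  \]
  where $I$ runs over the closed arcs of $\T$. (Very short arcs show that $\Delta(f)\ge1$.)
\end{Def}
\begin{cor}\label{cor:Discrepancy}
  We have $m(f)\gg\Delta(f)^{-3}$.
\end{cor}
\begin{proof}
  We may assume that $m(f)\le1$. Write $\alpha_j=\abs{\alpha_j}e^{i\theta_j}$ with $0\le\theta_j<2\pi$. Following a standard device of Schur, put $g=\prod_j(z-e^{i\theta_j})$. For $\abs z=1$ we have $\abs{z-\alpha_j}\ge\abs{\alpha_j}^{1/2}\abs{z-e^{i\theta_j}}$, and so
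  \[
    \abs{f(z)}\ge\abs{a_0a_d}^{1/2}\abs{g(z)}\ge\abs{g(z)}.
  \]
  Now $m_+(f)-m(f)$ is the mean of $\max(-u_f,0)$. It is therefore at most $\norm{u_g}_1\le\norm{u_g}_2$.

  For $0\le x<2\pi$, let $D(x)=\#\{j:\theta_j\le x\}-dx/(2\pi)$, so that $\abs{D(x)}\le\Delta(f)$. For $n\ne0$,
  \[
    \abs{\widehat{u_g}(n)}=\frac1{2\abs n}\Bigl\lvert\sum_je^{in\theta_j}\Bigr\rvert=\pi\,\lvert\widehat D(n)\rvert,
  \]
  while $\widehat{u_g}(0)=0$. By Parseval's identity, $\norm{u_g}_2\le\pi\Delta(f)$. Thus $1+m_+(f)\ll\Delta(f)$, and Theorem \ref{thm:Main} applies.
\end{proof}

We close with two questions that the method leaves open.
\begin{question}
  Is there a lower bound of the form $m(g)\gg(\log L(g))^{-C}$ for all $g\in\Z[z]$ with $m(g)>0$, irreducible or not? Corollary \ref{cor:Length} does not give one directly, since an irreducible factor can be much longer than $g$.
\end{question}
\begin{question}
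  Does Corollary \ref{cor:Length} remain true with the number of nonzero coefficients of $f$ in place of $L(f)$?
\end{question}

\begin{thebibliography}{DLS83}
\bibitem[AZ00]{AZ} F.~Amoroso and U.~Zannier, \emph{A relative Dobrowolski lower bound over abelian extensions}, Ann. Scuola Norm. Sup. Pisa Cl. Sci. (4) \textbf{29} (2000), 711--727.

\bibitem[CS82]{CS} D.~C. Cantor and E.~G. Straus, \emph{On a conjecture of D.~H. Lehmer}, Acta Arith. \textbf{42} (1982), 97--100.

\bibitem[DLS83]{DLS} E.~Dobrowolski, W.~Lawton and A.~Schinzel, \emph{On a problem of Lehmer}, in: Studies in Pure Mathematics, Birkh\"auser, Basel, 1983, 135--144.

\bibitem[Dob79]{Dob79} E.~Dobrowolski, \emph{On a question of Lehmer and the number of irreducible factors of a polynomial}, Acta Arith. \textbf{34} (1979), 391--401.

\bibitem[Dob06]{Dob06} E.~Dobrowolski, \emph{Mahler's measure of a polynomial in terms of the number of its monomials}, Acta Arith. \textbf{123} (2006), 201--231.

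\bibitem[DP]{DP} A.~Dubickas and I.~Pritsker, \emph{Lower bounds for Mahler-type measures of polynomials}, available at \url{https://math.okstate.edu/people/igor/}.

\bibitem[DS16]{DS} E.~Dobrowolski and C.~Smyth, \emph{Mahler measures of polynomials that are sums of a bounded number of monomials}, arXiv:1606.04376.

\bibitem[FRL06]{FRL} C.~Favre and J.~Rivera-Letelier, \emph{\'Equidistribution quantitative des points de petite hauteur sur la droite projective}, Math. Ann. \textbf{335} (2006), 311--361.

\bibitem[Gar81]{Garnett} J.~B. Garnett, \emph{Bounded Analytic Functions}, Academic Press, New York, 1981.

\bibitem[Lan02]{Lang} S.~Lang, \emph{Algebra}, revised third edition, Springer, New York, 2002.

\bibitem[Leh33]{Lehmer} D.~H. Lehmer, \emph{Factorization of certain cyclotomic functions}, Ann. of Math. (2) \textbf{34} (1933), 461--479.

\bibitem[Mat96]{Matveev} E.~M. Matveev, \emph{A relationship between the Mahler measure and the discriminant of algebraic numbers}, Mat. Zametki \textbf{59} (1996), 415--420.

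\bibitem[Mig78]{Mignotte} M.~Mignotte, \emph{Entiers alg\'ebriques dont les conjugu\'es sont proches du cercle unit\'e}, S\'eminaire Delange--Pisot--Poitou, 1977/78.

\bibitem[Rau85]{Rausch} U.~Rausch, \emph{On a theorem of Dobrowolski about the product of conjugate numbers}, Colloq. Math. \textbf{50} (1985), 137--142.

\bibitem[Smy07]{Smyth} C.~Smyth, \emph{The Mahler measure of algebraic numbers: a survey}, arXiv:math/0701397.

\bibitem[Ste78]{Stewart} C.~L. Stewart, \emph{On a theorem of Kronecker and a related question of Lehmer}, S\'eminaire de Th\'eorie des Nombres de Bordeaux, 1977/78.

\bibitem[STR26]{Signed} \emph{Signed trace residues and cyclotomic sparsity below the smallest Pisot number}, preprint, arXiv:2612.41610.
\end{thebibliography}

\end{document}
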